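\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ngl}{O(n^{-\infty})}
\newcommand{\ii}{\mathrm i}
\newcommand{\imax}{\mathbf 1^{\max}_x}
\newcommand{\imin}{\mathbf 1^{\min}_x}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The exclusion process with slow bonds]{From the KPZ equation to the KPZ fixed point\\ for the exclusion process with slow bonds}
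\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simple exclusion process at density $\frac12$ in which particles cross the bond $\{x-1,x\}$ at rates $\frac{c_x}{2}\pm\frac{a}{2n^\gamma}$. The model of Franco, Gon\c calves and Simon is the case of one slow bond, $c_0=\alpha n^{-\beta}$ and $c_x=1$ elsewhere. We determine its fluctuations in the whole range $0\le\beta\le\gamma\le\frac12$, in and out of equilibrium. For $\gamma=\frac12$ the height function converges to the KPZ equation from every continuous initial profile with a linear upper bound. For $\gamma<\frac12$ it converges to the KPZ fixed point from every upper semicontinuous profile with a linear upper bound, and the basic coupling converges to the directed landscape. For $\gamma<\frac12$ we need no assumption on the conductances $c_x$ other than boundedness and non-negativity of the rates, so any set of bonds may be slow. The proof is a comparison with the totally asymmetric process.
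\end{abstract}

\maketitle

\section{Introduction}

Driven particle systems in one dimension are expected to forget most details of their dynamics at large scales. If the drive is weak and suitably tuned, the height function should be described by the Kardar-Parisi-Zhang (KPZ) equation. If it is stronger, the limit should be the KPZ fixed point. The first prediction has been confirmed for many models, while the second is known mainly for exactly solvable ones. Defects are a severe test of both: one bond with a reduced rate already changes the macroscopic current of the totally asymmetric simple exclusion process (TASEP) \cite{BSS}.

In this paper we treat defects which alter the symmetric part of the dynamics and keep the drift. Particles live on $\Z$, at most one per site, and cross the bond $\{x-1,x\}$ at rate
\begin{equation}\label{rates}
\frac{c_x}{2}+\frac{a}{2n^\gamma}\ \text{ to the right},\qquad \frac{c_x}{2}-\frac{a}{2n^\gamma}\ \text{ to the left}.
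\end{equation}
The Bernoulli measures are invariant whatever the conductances $c_x$. As soon as $c_x$ depends on $x$, so does the ratio of the two rates, and the usual microscopic Cole-Hopf transform no longer linearizes the dynamics.

For $c_x\equiv1$ and $\gamma=\frac12$, Bertini and Giacomin \cite{BG} derived the KPZ equation. For $c_x\equiv1$ and $\gamma=0$, the limit is the KPZ fixed point. This is due to Matetski, Quastel and Remenik \cite{MQR} for the TASEP; for partial asymmetry see Quastel and Sarkar \cite{QS} and Aggarwal, Corwin and Hegde \cite{ACH1,ACH2}, and \cite{ACS} for the ring. For exclusion processes which are not exactly solvable, the comparison method of \cite{QS} gives the KPZ fixed point in a regime which is a small perturbation of the TASEP; see the account in \cite{DZ}.

The model with one slow bond, $c_0=\alpha n^{-\beta}$ with $\beta\le\gamma$, was introduced by Franco, Gon\c calves and Simon \cite{FGS}. Starting from equilibrium, they obtained Ornstein-Uhlenbeck limits for $\gamma>\frac12$. For $\gamma=\frac12$ they showed that the limit points of the density field are energy solutions of the stochastic Burgers equation, which were later proved to be unique \cite{GP}. Yang \cite{Y2} obtained the KPZ equation from near-stationary initial data when $\beta$ is below a small unspecified constant, and pointed out that his method does not reach $\beta$ close to $\frac12$. We know of no result on this model for $\gamma<\frac12$.

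We prove convergence for every $\beta\le\gamma\le\frac12$, without stationarity. The picture becomes the following.
\begin{center}
\smallskip
\begin{tabular}{lllll}
asymmetry & limit & conductances & initial data & \\ \hline
$\gamma>\frac12$ & Ornstein-Uhlenbeck & one slow bond & equilibrium & \cite{FGS}\\[2pt]
$\gamma=\frac12$ & KPZ equation & sparse defects & continuous & Theorem \ref{thm:eq}\\[2pt]
$\gamma<\frac12$ & KPZ fixed point & arbitrary & semicontinuous & Theorem \ref{thm:fp}
\end{tabular}
\smallskip
\end{center}
The last line is the main result. It covers, for instance, periodic conductances and every realization of bounded random conductances. It appears to be new for $c_x\equiv 1$ as well, when $0<\gamma<\frac12$. The exponent $\frac12$ is sharp, since at $\gamma=\frac12$ the limit depends on the conductances. The only model whose exact solution enters the proof of this result is the TASEP.

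The proof rests on a comparison principle at equilibrium, which takes the role played in \cite{FGS} by the Boltzmann-Gibbs principle. We cut time into about $\delta^{-3}$ layers, in each of which the rescaled height moves by about $\delta$, and we replace the dynamics by the TASEP in one layer at a time. We show that, up to a small error, the future depends on the current height $h$ through quantities $\max(h+G)$, and the past through quantities $\min(h-F)$. The two dynamics share their invariant measure, so a replacement costs only $\delta^2$, and only on the event that a near-maximizer of $h+G$ is close to a near-minimizer of $h-F$. A peak and a valley at the same place are negatively correlated by the Harris inequality, and this event has probability at most about $\delta^2$. The total cost is $\delta^{-3}\cdot\delta^2\cdot\delta^2=\delta$, up to logarithms.

Several ideas come from earlier work. Comparing exclusion processes by Duhamel's formula and Dirichlet forms, with an average over translations, is the method of \cite{QS}. A replacement of time layers governed by sets of near-maximizers is used in \cite{DZ} to characterize the directed landscape. The control of second class particles by a blocking measure goes back to \cite{BS}, and is used in \cite{QS,ACH2}. Lemma \ref{lem:exp} is a version of an identity of Rains \cite{Rains,EJS}, which was applied to the homogeneous exclusion process in \cite{LS}. Reaching general initial data by conditioning the stationary process is done in \cite{Y1,ACH2,DZ}. The main new ingredients are the estimate for one layer (Proposition \ref{prop:layer}) and the bound on the meeting of peaks and valleys (Lemma \ref{lem:overlap}).

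We work at density $\frac12$, for which the characteristics run along the defects, and we do not treat other densities. At $\gamma=\frac12$ we treat neither the narrow wedge nor dense defects.

The paper is organized as follows. Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:elements} collects estimates which hold uniformly in the conductances. In Section \ref{sec:proof} we deduce the limit theorems from the comparison principle, which is proved in Section \ref{sec:comp}. Section \ref{sec:aux} contains the estimates on near-maximizers and a lower bound for the narrow wedge.

\section{Notations and definitions}\label{sec:model}

\subsection{The model}
Fix $a>0$, $c_*\ge1$ and $\gamma\in[0,\frac12]$. For each large $n$ let $(c_x)_{x\in\Z}=(c^n_x)_{x\in\Z}$ satisfy
\begin{equation}\label{hyp}
an^{-\gamma}\le c_x\le c_* .
\end{equation}
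The lower bound says that the rates \eqref{rates} are non-negative. We speed up time by $n^\gamma/a$. The rates across $\{x-1,x\}$ then become $1+q_x$ to the right and $q_x$ to the left, where
\[
\sigma_x:=1+2q_x=c_xn^\gamma/a .
\]
The TASEP is the case $q\equiv0$. Set
\[
Q:=\max\{c_*n^\gamma/a,\ \log^4n\},\qquad R:=2Q\log^2n .
\]
We call a sequence $q$ \emph{admissible} if $0\le q_x\le Q$ for all $x$. This class is invariant under translations.

A \emph{height function} is a map $h:\Z\to\R$ with increments $\pm1$. It encodes the configuration $\eta\in\{0,1\}^\Z$ given by $h(x+1)-h(x)=2\eta(x)-1$. Let $h^x$ be obtained from $h$ by replacing $h(x)$ with $h(x-1)+h(x+1)-h(x)$, and put $\nabla_x\varphi(h)=\varphi(h^x)-\varphi(h)$. Let $\imax$ and $\imin$ be the indicators that $h$ has a local maximum, respectively minimum, at $x$. The height process $h_t$ has generator
\[
L^q\varphi=\sum_{x\in\Z}(q_x+\imax)\nabla_x\varphi ,
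\]
and we denote its semigroup by $P^q_t$.

\subsection{The basic coupling}
Each site $x$ carries an independent Poisson clock of rate $\sigma_x$. Each ring is independently marked \emph{up} with probability $q_x/\sigma_x$, and \emph{down} otherwise. At a ring, $h(x)$ is replaced by
\[
\min\{h(x-1),h(x+1)\}+1\ \text{ (up)},\qquad \max\{h(x-1),h(x+1)\}-1\ \text{ (down)}.
\]
We write $\Phi_{s,t}h$ for the result at time $t$ of starting from $h$ at time $s$, and $\Phi_t=\Phi_{0,t}$. A superscript $q$ is added when needed. These maps preserve the pointwise order and commute with the addition of constants, so they are contractions in the supremum norm. A ring sorts the pair $(\eta(x-1),\eta(x))$, so the order between configurations $\eta$ is preserved as well.

Intervals are sets of integers. For an interval $I$ put
\[
h_I(x):=\max_{z\in I}\{h(z)-|x-z|\}.
\]
This is the smallest height function which agrees with $h$ on $I$. If $\max I\le\min I'$, then $h_{I'}-h_I$ is non-decreasing with values in $2\Z$, and $h_I\vee h_{I'}$ is given by the same formula with $I\cup I'$ in place of $I$. For finite $I$ we denote by $I^-$ and $I^+$ the left and right components of $\Z\setminus I$. Finally, let
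\[
\mc G_{s,t}(z,y):=\big(\Phi_{s,t}(-|\cdot-z|)\big)(y),\qquad \mc G_t:=\mc G_{0,t}.
\]

\subsection{Invariant measures}
For $|b|<1$ let $\nu_b$ be the law of the height function with $h(0)=0$ and i.i.d.\ increments of mean $b$, and put $\nu=\nu_0$. For every admissible $q$, the law of the increments is invariant; this is the case $\theta=0$ of Lemma \ref{lem:exp}. We write $\E^q$ for the expectation when $h_0\sim\nu$. Random initial data are always independent of the clocks.

\subsection{Conventions}\label{ss:conv}
Constants $C$ may depend on $a,c_*,\gamma$ and on parameters declared fixed. We write $\ngl$ for a quantity which is $O(n^{-p})$ for every $p$, uniformly in admissible $q$, in times up to $n^2$, in sites and in initial data. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\ngl$.

We use two standard facts. First, if $h=h'$ on $[y-k,y+k]$, then $\Phi_th(y)=\Phi_th'(y)$ unless $k$ consecutive clocks on one side of $y$ ring in order. Hence
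\begin{equation}\label{speed}
\P\big(\Phi_th(y)\ne\Phi_th'(y)\big)\le 2(3Qt)^k/k!\,,
\end{equation}
which is at most $2^{-k}$ for $t\le n^2$ and $k\ge n^3$. Second, w.o.p.\ no clock at a site $|x|\le n^5$ rings more than $\log^2n$ times in any interval $[j/n,(j+1)/n]\subset[0,n^2]$. So an inequality between heights which holds w.o.p.\ at each fixed $(t,y)$ holds w.o.p.\ at all $t\le n^2$ and $|y|\le n^5$ at once, after changing each height by $O(\log^2n)$.

\section{Statement of the main results}\label{sec:results}

\subsection{The comparison principle}
Let $\bar q$ be the sequence corresponding to $c_x\equiv1$, and set
\[
\varepsilon_n:=\sup_{z\in\Z}\ \frac1n\sum_{x=z+1}^{z+n}\frac{(c_x-1)^2}{c_x}.
\]

\begin{theorem}[Comparison principle]\label{thm:comp}
Fix $k\ge1$ and $T>0$. Let $0\le t_1\le\dots\le t_k\le Tn^{3/2}$, let $y_j\in\Z$ and $\theta_j\in\R$ satisfy $|y_j|\le Tn$ and $|\theta_j|\le T$, and put
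\[
\mc Z=\exp\Big(\frac{\ii}{\sqrt n}\sum_{j=1}^k\theta_jh_{t_j}(y_j)\Big).
\]
\begin{enumerate}
\item[(i)] If $\gamma<\frac12$, then for every admissible $q$,
\[
|\E^q\mc Z-\E^0\mc Z|\le C\,(Q/\sqrt n)^{1/10}\log^{26}n .
\]
\item[(ii)] If $\gamma=\frac12$, then $|\E^q\mc Z-\E^{\bar q}\mc Z|\le C\varepsilon_n^{1/4}$.
\end{enumerate}
\end{theorem}

The limit theorems concern the \emph{height fluctuation field} started from $h$,
\begin{equation}\label{field}
\fh^n[h](t,u):=n^{-1/2}\big\{\Phi_{2n^{3/2}t}h(2nu)+n^{3/2}t\big\},\qquad t\ge0,\ u\in\R,
\end{equation}
with linear interpolation in space. For the original rates \eqref{rates}, the time scale is $2n^{3/2+\gamma}/a$, which is diffusive when $\gamma=\frac12$. The symbol $\Rightarrow$ denotes convergence in distribution for uniform convergence on compact sets. We let $B$ be a two-sided Brownian motion with $B(0)=0$ and $\E B(u)^2=2|u|$, independent of everything else.

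\subsection{The KPZ equation}
Let $\ff:\R\to\R$ be continuous with $\ff(u)\le A(1+|u|)$, and let $\dot{\mc W}$ be a space-time white noise. The equation
\[
\partial_tZ=\frac1{4a}\partial_u^2Z+\sqrt a\,Z\dot{\mc W},\qquad Z(0,\cdot)=e^{a\ff},
\]
has a unique mild solution. It is continuous and positive, and it depends linearly and monotonically on the initial condition \cite{BG,Mu,AJRS}. We set
\[
\Psi^{\rm eq}\ff:=a^{-1}\log Z+a^2t/12 .
\]
This is the Cole-Hopf solution of $\partial_t\fh=\frac1{4a}\partial_u^2\fh+\frac14(\partial_u\fh)^2+a^{-1/2}\dot{\mc W}$, up to the linear term in $t$. In our normalization, the theorem of Bertini and Giacomin \cite{BG} says:
\begin{equation}\label{inputBG}
\text{if $\gamma=\tfrac12$, $q=\bar q$ and $h\sim\nu$, then }\ \fh^n[h]\Rightarrow\Psi^{\rm eq}B .
\end{equation}
(Their transform is $\exp(\kappa h_t+\lambda t)$ with $\tanh\kappa=1/\sigma$, $\lambda=\sigma-\sqrt{\sigma^2-1}$ and $\sigma=\sqrt n/a$. The term $a^2t/12$ comes from $\lambda-\kappa/2\sim-1/(24\sigma^3)$.)

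\subsection{The KPZ fixed point}
Let $\mc L(u,s;v,t)$ be the directed landscape \cite{DOV}. It is continuous on $\{s<t\}$. By \cite[Corollary 10.7]{DOV}, for each $T$ there is an almost surely finite $K$ such that
\begin{equation}\label{shape}
\big|\mc L(u,0;v,t)+(u-v)^2/t\big|\le Kt^{1/4}\log^2(2+|u|),\qquad u\in\R,\ |v|\le T,\ 0<t\le T.
\end{equation}
Let $\ff:\R\to[-\infty,\infty)$ be upper semicontinuous, with $\ff\not\equiv-\infty$ and $\ff(u)\le A(1+|u|)$. The KPZ fixed point started from $\ff$ is
\[
\Psi^{\rm fp}\ff(t,v):=\sup_{u\in\R}\{\ff(u)+\mc L(u,0;v,t)\},\qquad \Psi^{\rm fp}\ff(0,\cdot)=\ff .
\]
We use the convergence of the TASEP \cite{MQR}, in the variational form of \cite{NQR,DV}; it is also contained in the main theorem of \cite{ACH2}:
\begin{equation}\label{inputMQR}
\text{if $q\equiv0$ and $h\sim\nu$, then }\ \fh^n[h]\to\Psi^{\rm fp}B\ \text{ in finite-dimensional distributions.}
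\end{equation}

We say that $\ff_k\to\ff$ \emph{in UC} if, for every $u$, we have $\limsup\ff_k(u_k)\le\ff(u)$ whenever $u_k\to u$, and $\ff_k(u_k)\to\ff(u)$ for some sequence $u_k\to u$. Both limits are continuous in the initial condition. Precisely, if $\ff_k(u)\le A(1+|u|)$ for all $k$, then almost surely:
\begin{enumerate}
\item[(C1)] if the $\ff_k$ are continuous and converge locally uniformly to $\ff:\R\to\R$, then $\Psi^{\rm eq}\ff_k\to\Psi^{\rm eq}\ff$ and $\Psi^{\rm fp}\ff_k\to\Psi^{\rm fp}\ff$ locally uniformly on $[0,\infty)\times\R$;
\item[(C2)] if $\ff_k\to\ff$ in UC, then $\Psi^{\rm fp}\ff_k\to\Psi^{\rm fp}\ff$ locally uniformly on $(0,\infty)\times\R$.
\end{enumerate}
For $\Psi^{\rm eq}$, use linearity, monotonicity and the bound $|e^{a\ff_k}-e^{a\ff}|\le o(1)\,e^{2aA(1+|u|)}$. For $\Psi^{\rm fp}$, the bound \eqref{shape} confines the suprema to a compact set.

\subsection{Limits of the height fluctuation field}
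Let $h^n$ be deterministic height functions and put $\ff^n(u)=n^{-1/2}h^n(2nu)$. We assume throughout that, for some $A$,
\begin{equation}\label{growth}
\ff^n(u)\le A(1+|u|)\qquad\text{for all $n$ and $u$.}
\end{equation}

\begin{theorem}[KPZ equation]\label{thm:eq}
Let $\gamma=\frac12$, and assume \eqref{hyp} and $\varepsilon_n\to0$. If $\ff^n$ converges locally uniformly to a continuous function $\ff:\R\to\R$, then $\fh^n[h^n]\Rightarrow\Psi^{\rm eq}\ff$ on $[0,\infty)\times\R$.
\end{theorem}

For the model of \cite{FGS} we have $\varepsilon_n\le Cn^{\beta-1}$. So the theorem applies to every $\beta\le\frac12$ for which the model is defined. It still applies with $o(n^{1-\beta})$ such bonds in each interval of length $n$.

\begin{theorem}[KPZ fixed point]\label{thm:fp}
Let $0\le\gamma<\frac12$, and let the conductances be any sequence satisfying \eqref{hyp}.
\begin{enumerate}
\item[(i)] If $\ff^n$ converges locally uniformly to a continuous function $\ff:\R\to\R$, then $\fh^n[h^n]\Rightarrow\Psi^{\rm fp}\ff$ on $[0,\infty)\times\R$.
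\item[(ii)] If $\ff^n\to\ff$ in UC, where $\ff\not\equiv-\infty$ is upper semicontinuous, then $\fh^n[h^n]\Rightarrow\Psi^{\rm fp}\ff$ on $(0,\infty)\times\R$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Directed landscape]\label{cor:dl}
For $\gamma<\frac12$ and under \eqref{hyp}, the variables
\[
\mc L^n(u,s;v,t):=n^{-1/2}\big\{\mc G_{2n^{3/2}s,\,2n^{3/2}t}(\lfloor2nu\rfloor,\lfloor2nv\rfloor)+n^{3/2}(t-s)\big\},
\]
indexed by rational $u,v$ and $s<t$, converge jointly in distribution to $\mc L(u,s;v,t)$.
\end{corollary}

\begin{remark}
By Skorokhod's representation, both theorems extend to random initial data which converge in distribution and satisfy \eqref{growth} with a tight constant $A$. At $\gamma=\frac12$, taking $c_x\equiv c$ replaces $a$ by $a/c$ in the limit. So some hypothesis on the conductances is needed in Theorem \ref{thm:eq}, and Theorem \ref{thm:fp} does not extend to $\gamma=\frac12$.
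\end{remark}

\section{Elements of proof}\label{sec:elements}

In this section $q$ is any admissible sequence.

\subsection{An exponential identity and duality}
For $\theta\in\mathbb C$ let $\mc C_\theta$ be the set of functions $\varphi(h)=e^{\theta h(0)}\tilde\varphi(\eta)$ such that $\tilde\varphi$ is bounded, and its oscillation over configurations which agree on $[-k,k]$ decays faster than every exponential in $k$. We have \eqref{speed}, and $|h_t(0)-h_0(0)|$ is at most twice a Poisson variable. Hence $L^q$ and $P_t^q$ preserve $\mc C_\theta$, and the Kolmogorov equations hold on it, as in \cite[Chapter I]{Lig}.

\begin{lemma}\label{lem:exp}
Let $h(0)=0$, and let $h$ have independent increments, of mean $\tanh\mu_-$ to the left of $0$ and $\tanh\mu_+$ to the right. Put $\theta=\mu_--\mu_+$. For $\varphi\in\mc C_\theta$,
\[
\E\varphi(\Phi_th)=e^{-t(\tanh\mu_--\tanh\mu_+)/2}\,\E\varphi(h).
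\]
\end{lemma}

\begin{proof}
We claim that $\E\varphi(h^x)=\E\varphi(h)$ for all $x$ and all $\varphi\in\mc C_\theta$. For $x\neq0$ the flip exchanges two increments with the same law. For $x=0$ it lowers a local maximum by $2$, or raises a local minimum by $2$. The resulting factor $e^{\mp2\theta}$ is compensated by the ratio $e^{2\theta}$ between the probabilities of a maximum and of a minimum.

By the claim, $\nabla_x\varphi$ has mean zero. Applied to $\imin\varphi$, the claim gives
\[
\E[\imax\nabla_x\varphi]=\E[(\imin-\imax)\varphi]=\E[(\eta(x)-\eta(x-1))\varphi].
\]
The sum over $x$ telescopes, and $\E[\eta(x)\varphi]\to\frac12(1+\tanh\mu_\pm)\E\varphi$ as $x\to\pm\infty$. Thus $\E L^q\varphi=-\frac12(\tanh\mu_--\tanh\mu_+)\E\varphi$. Apply this to $P^q_t\varphi$.
\end{proof}

Now let $\theta$ be imaginary, $\varphi\in\mc C_\theta$ and $\psi\in\mc C_{-\theta}$. Then $\psi\varphi$ depends only on $\eta$. We set $\langle\psi,\varphi\rangle=\int\psi\varphi\,d\nu$ and $\|\varphi\|^2=\langle\bar\varphi,\varphi\rangle$. The law of $\eta$ is invariant under flips, so
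\begin{align*}
\langle\psi,\nabla_x\varphi\rangle&=-\tfrac12\langle\nabla_x\psi,\nabla_x\varphi\rangle,\\
\langle\psi,\imax\nabla_x\varphi\rangle&=\langle\imin\nabla_x\psi,\varphi\rangle+\int(\eta(x)-\eta(x-1))\psi\varphi\,d\nu .
\end{align*}
The last term sums to zero over $x$. Hence the adjoint of $L^q$ is $\sum_x(q_x+\imin)\nabla_x$. This is the generator of the flow $\Phi^{q,*}_th:=-\Phi^q_t(-h)$, whose semigroup we call $P^{q,*}_t$. Differentiating $\langle P^{q',*}_{\tau-s}\psi,P^q_s\varphi\rangle$ and $\|P^q_s\varphi\|^2$ in $s$, we obtain
\begin{equation}\label{duhamel}
\langle\psi,(P^q_\tau-P^{q'}_\tau)\varphi\rangle=-\frac14\int_0^\tau\sum_x(\sigma_x-\sigma'_x)\big\langle\nabla_xP^{q',*}_{\tau-s}\psi,\nabla_xP^q_s\varphi\big\rangle\,ds
\end{equation}
and
\begin{equation}\label{energy}
\int_0^\infty\sum_x\sigma_x\|\nabla_xP^q_s\varphi\|^2\,ds\le2\|\varphi\|^2 .
\end{equation}
The bound \eqref{energy} also holds for $P^{q,*}$.

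\subsection{An approximate variational formula}
The TASEP commutes with taking maxima of height functions \cite{Sep}. The next lemma bounds the error for general $q$.

\begin{lemma}\label{lem:max}
Let $f,g$ be height functions such that $g-f$ is monotone with values in $2\Z$. Fix $t$ and $y$, and put
\[
d=|\Phi_tf(y)-\Phi_tg(y)|,\qquad \Delta=\Phi_t(f\vee g)(y)-\Phi_tf(y)\vee\Phi_tg(y)\ge0 .
\]
Then w.o.p.\ we have $\Delta\le24Qe^{-d/(4Q)}+\log^2n\le25Q$, and $\Delta=0$ if $d\ge R/2$.
\end{lemma}

\begin{proof}
We may assume that $g-f$ is non-decreasing. On each side of $y$ choose the nearest site whose clock is silent during $[0,t]$. Discard all rings which are not between these two sites. This does not affect the heights at $y$, and finitely many rings remain. Let $f_s,g_s,m_s$ be the evolutions of $f$, $g$ and $f\vee g$. Their increments satisfy $\eta^f\le\eta^m\le\eta^g$ at all times.

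Call a ring at $x$ \emph{hidden} if, on both edges adjacent to $x$, the function $f_s$ decreases and $g_s$ increases. Such a ring changes neither $f_s$ nor $g_s$. Define an auxiliary height function $\Gamma_s$ as follows. Start from $\Gamma_0(k)=|k|$. At each hidden ring at $x$, update $\Gamma_s$ at the site $k=(g_s(x)-f_s(x))/2$, with the same mark. We claim that
\begin{equation}\label{label}
m_s=\tfrac12(f_s+g_s)+\Gamma_s\big(\tfrac12(g_s-f_s)\big).
\end{equation}
This holds at $s=0$. At a hidden ring, $f_s+g_s$ is constant on $\{x-1,x,x+1\}$, the function $(g_s-f_s)/2$ takes the values $k-1,k,k+1$ there, and it takes the value $k$ nowhere else. So \eqref{label} is preserved. After any other ring, one of the two edges adjacent to $x$ has $\eta^f=\eta^m=\eta^g$. The identity at $x$ then follows from the identity at the other end of this edge.

Condition on the times and sites of the rings, on which of them are hidden, and on the marks of the others. This determines $f_s$ and $g_s$. Changing the hidden marks does not change the conditioning, so these marks are still independent. Each is up with probability at most $Q/(1+2Q)$. By monotonicity, $\Gamma_t$ is stochastically dominated by any law $\pi$ which is carried by functions $\Gamma\ge|\cdot|$ and is invariant under updates with up-probability $Q/(1+2Q)$.

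Put $\vartheta=Q/(1+Q)$. We take $\pi(\Gamma)$ proportional to $\vartheta^{\sum_k(\Gamma(k)-|k|)/2}$, on the height functions equal to $|k|$ for large $|k|$. It is invariant by detailed balance, and it has the following description. Index the edges by $j\in\Z+\frac12$, and declare the edge $j$ \emph{reversed} independently with probability $\vartheta^{|j|}/(1+\vartheta^{|j|})$. Condition on having equally many reversed edges on the two sides of $0$. Then $\Gamma(k)-|k|$ is twice the number of reversed edges beyond $k$, as seen from $0$.

Before the conditioning, the number of reversed edges beyond $k$ has mean at most $(1+Q)\vartheta^{|k|}\le2Qe^{-|k|/(2Q)}$. In particular, the numbers on the two sides of $0$ are i.i.d., and each is at most $4Q$ with probability at least $\frac12$. So they are equal with probability at least $1/(20Q)$. By \eqref{label}, $\Delta=\Gamma_t(k)-|k|$ for a site $k$ with $|k|=d/2$. Therefore
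\[
\P(\Delta\ge2i\mid d)\le20Q\,\lambda^i/i!\,,\qquad \lambda=2Qe^{-d/(4Q)} .
\]
We have $\lambda^i/i!\le2^{-i}$ for $i\ge6\lambda$. Taking $i=\lceil\max(6\lambda,\frac12\log^2n)\rceil$ gives the first assertion, and taking $i=1$ gives the second.
\end{proof}

\begin{corollary}\label{cor:var}
Fix a height function $h$, a time $t\le n^2$ and a site $y$. The following hold w.o.p.
\begin{enumerate}
\item[(a)] We have
\[
0\le\Phi_th(y)-\max_{|z-y|\le n^3}\{h(z)+\mc G_t(z,y)\}\le R .
\]
\item[(b)] Fix a finite interval $I$ and put $d=\Phi_th(y)-\max_\pm\Phi_th_{I^\pm}(y)$. If $d\ge100Q$, then
\[
0\le\Phi_th(y)-\Phi_th_I(y)\le CQe^{-d/(4Q)}+2\log^2n .
\]
If $d\ge R$, then $\Phi_th(y)=\Phi_th_I(y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
All heights are evaluated at $y$. The lower bounds follow from monotonicity.

(a) In the setting of Lemma \ref{lem:max} we have w.o.p.\ $\Phi_t(f\vee g)\le\Phi_tf\vee(\Phi_tg+R)$, since $R/2+25Q\le R$. Note that no error is added to $\Phi_tf$. By \eqref{speed} we may replace $h$ by $h_{[y-n^3,y+n^3]}$. Apply the inequality to $f=h_{[y-n^3,z-1]}$ and $g=h_{\{z\}}$, for $z$ increasing up to $y+n^3$. The errors do not accumulate, and (a) follows.

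(b) Put $h'=h_I\vee h_{I^+}$, so that $h=h'\vee h_{I^-}$. The bound $\Delta\le25Q$ gives first $\Phi_th'\ge\Phi_th-25Q$ and then $\Phi_th_I\ge\Phi_th-50Q$. So for both pairs $(h',h_{I^-})$ and $(h_I,h_{I^+})$, the first evolution exceeds the second by at least $d-50Q$. Apply Lemma \ref{lem:max} to both pairs.
\end{proof}

\subsection{Estimates for the stationary process}

\begin{lemma}\label{lem:upper}
Let $h\sim\nu_b$ with $|b|\le\frac12$. Let $\ell\ge1$ and $t\le n^2$ satisfy $t\le\ell^{3/2}$ and $t|b|\le3\ell$. Put $X=\Phi_th(0)+t(1-b^2)/2$. Then, for $r\ge0$,
\[
\P\big(X>r\sqrt\ell+25Q\big)\le Ce^{-r}+\ngl,\qquad \E|X|\le C(\sqrt\ell+Q).
\]
\end{lemma}

\begin{proof}
Write $b=\tanh\mu$ and $\theta=\ell^{-1/2}$. Let $h'$ agree with $h$ on $[0,\infty)$, and have independent increments of mean $\tanh(\mu+\theta)$ on the left. Then $h_{[0,\infty)}\le h'$. By Lemma \ref{lem:exp} and Taylor's formula,
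\begin{align*}
\log\E e^{\theta(\Phi_th'(0)+t(1-b^2)/2)}&=-\tfrac t2\big\{\tanh(\mu+\theta)-\tanh\mu-\theta\tanh'\mu\big\}\\
&\le Ct\theta^2(|b|+\theta)\le C .
\end{align*}
The same bound holds for $h_{(-\infty,0]}$, using the parameter $\mu-\theta$ on the right. Lemma \ref{lem:max} applied to these two functions gives the tail bound. It also gives $\E X^+\le C(\sqrt\ell+Q)$, because $\E X^2\le Cn^5$ controls the exceptional event. By stationarity, $h_s(0)$ has mean drift $-(1-b^2)/2$. So $\E X=0$ and $\E|X|=2\E X^+$.
\end{proof}

\begin{proposition}\label{prop:apriori}
Let $\ell\ge2Q$ and $W=\max(4\sqrt\ell,Q)$, and let $t\le\min(\ell^2/W,n^2)$. Let $h\sim\nu_b$ with $|b|\le\ell^{-1/2}$. Fix $y$ and $r\ge C$. Outside an event of probability $Ce^{-r/C}+\ngl$,
\begin{equation}\label{apriori}
|\Phi_th(y)-h(y)+t/2|\le C\big(r\sqrt\ell+Qe^{-r/C}\big),
\end{equation}
and, if $r\ge\log^3n$,
\begin{equation}\label{local}
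\Phi_th(y)=\Phi_th_{[y-r\ell,\,y+r\ell]}(y).
\end{equation}
\end{proposition}

\begin{proof}
By translation we may take $y=0$. Put $\theta=\ell^{-1/2}$, $I_r=[-r\ell,r\ell]$ and $Y(f)=\Phi_tf(0)+t/2$. Let $h^\vee$ and $h^\wedge$ be the walks of Lemma \ref{lem:exp} with $(\mu_-,\mu_+)=(-\theta,\theta)$ and $(\theta,-\theta)$. Let $g^\pm\sim\nu_{\pm W/\ell}$, and note that $4\theta\le W/\ell\le\frac12$. All these walks are independent. Every assertion below holds outside an event of probability $Ce^{-r/C}+\ngl$.

Lemma \ref{lem:exp} gives $\E e^{-2\theta Y(h^\vee)}\le1$ and $\E e^{2\theta Y(h^\wedge)}\le e^{t\theta^3/3}\le e$. Hence
\begin{equation}\label{ap1}
Y(h^\vee)\ge-r\sqrt\ell/2,\qquad Y(h^\wedge)\le r\sqrt\ell .
\end{equation}
By Hoeffding's maximal inequality, $|h|$, $|h^\vee|$ and $|h^\wedge|$ are at most $2r\sqrt\ell$ on $I_r$. By contraction,
\begin{equation}\label{ap2}
Y(h_{I_r}),\ Y(h^\vee_{I_r})\text{ and }Y(h^\wedge_{I_r})\text{ differ by at most }4r\sqrt\ell .
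\end{equation}

Let $f$ be $h$ or $h^\vee$. The walk $g^\pm-f$ has drift at least $3W/(4\ell)$ in the direction of $\pm\infty$. Hence $f\le g^\pm-rW/2$ on $I_r^\pm$. Lemma \ref{lem:upper} gives $Y(g^\pm)\le W/2+rW/8+25W$. For $r$ large we get $Y(f_{I^\pm_r})\le-rW/4$. Corollary \ref{cor:var}(b) now shows that
\begin{equation}\label{ap3}
Y(f)\ge-rW/8\quad\text{implies}\quad Y(f)\le Y(f_{I_r})+e(r),
\end{equation}
where $e(r)=C(Qe^{-r/32}+\log^2n)$. If $r\ge\log^3n$, we can replace $e(r)$ by $0$.

By \eqref{ap1}, the implication \eqref{ap3} applies to $h^\vee$. With \eqref{ap2} this gives
\[
Y(h)\ge Y(h_{I_r})\ge-5r\sqrt\ell-e(r)\ge-C_1rW .
\]
So \eqref{ap3} applies to $h$, with $r'=8C_1r$ in place of $r$. Using \eqref{ap1} and \eqref{ap2} again,
\[
Y(h)\le Y(h_{I_{r'}})+e(r')\le5r'\sqrt\ell+e(r'),
\]
and $Y(h)=Y(h_{I_{r'}})$ if $r'\ge\log^3n$. Since $\log^2n\le\sqrt\ell$, the proposition follows with $r'$ in place of $r$.
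\end{proof}

\begin{corollary}[Tightness]\label{cor:tight}
Fix $b'\in\R$ and let $h\sim\nu_{b'/\sqrt n}$. The fields $\fh^n[h]$ are tight for uniform convergence on compact subsets of $[0,\infty)\times\R$, and their limit points are continuous.
\end{corollary}

\begin{proof}
Take $C_1$ large, then $\delta_0$ small, and let $1/n\le\delta\le\delta_0$. Since $Q\le C\sqrt n$, Proposition \ref{prop:apriori} applies with $\ell=C_1n\sqrt\delta$, $r=\delta^{-1/8}$ and any $t\le2\delta n^{3/2}$. By stationarity, an increment of $\fh^n[h]$ over a time lag at most $\delta$ therefore exceeds $C\delta^{1/8}$ with probability at most $C\exp(-\delta^{-1/8}/C)+\ngl$. The same bound holds for increments in space, because the height is a random walk at each time. Dyadic chaining gives a uniform modulus of continuity on a grid of mesh of order $1/n$. For $\delta$ of order $1/n$ the bound holds w.o.p. Together with Subsection \ref{ss:conv}, this controls the oscillation inside all cells of the grid.
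\end{proof}

\section{Proof of Theorem \ref{thm:eq} and Theorem \ref{thm:fp}}\label{sec:proof}

We write $\Psi$ for $\Psi^{\rm eq}$ if $\gamma=\frac12$, and for $\Psi^{\rm fp}$ if $\gamma<\frac12$. Theorem \ref{thm:comp}, together with \eqref{inputBG} or \eqref{inputMQR}, identifies the finite-dimensional limits of the stationary field. By Corollary \ref{cor:tight},
\begin{equation}\label{stat}
\fh^n[h]\Rightarrow\Psi B\qquad\text{for }h\sim\nu .
\end{equation}

\subsection{Localization}

\begin{lemma}\label{lem:loc}
Let $\mc K\subset[0,\infty)\times\R$ be compact. Let $h^n$ be possibly random, and satisfy \eqref{growth} with probability tending to $1$. Suppose that $\inf_{\mc K}\fh^n[h^n]$ is bounded below in probability. Then, with $I=[-2Kn,2Kn]$,
\[
\sup_{\mc K}\big|\fh^n[h^n]-\fh^n[h^n_I]\big|\to0
\]
in probability, as $n\to\infty$ and then $K\to\infty$.
\end{lemma}

\begin{proof}
We may assume $A>0$. Let $g^\pm\sim\nu_{\pm A/\sqrt n}$; after rescaling, these walks have drifts $\pm2A$. For each $M$ we have $h^n\le g^\pm-M\sqrt n$ on $I^\pm$, with probability tending to $1$ in the double limit. On this event $\fh^n[h^n_{I^\pm}]\le\fh^n[g^\pm]-M$. By Corollary \ref{cor:tight}, $\sup_{\mc K}\fh^n[h^n_{I^\pm}]\to-\infty$ in probability. So the gap $d$ of Corollary \ref{cor:var}(b) satisfies $d/\sqrt n\to\infty$, uniformly on $\mc K$. Since $Q\le C\sqrt n$, that corollary and Subsection \ref{ss:conv} give the claim.
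\end{proof}

\subsection{Continuous initial profiles}

\begin{proof}[Proof of Theorem \ref{thm:eq} and Theorem \ref{thm:fp}(i)]
Subtracting constants, we may assume that $h^n(0)=\ff(0)=0$. For $k\ge1$ choose $\epsilon_k\in(0,1/k)$ which is not an atom of $\sup_{[-k,k]}|B-\ff|$. Let $B^k$ be $B$ conditioned on the event that this supremum is less than $\epsilon_k$; this event has positive probability. Let $g^{n,k}$ have law $\nu$, conditioned on the same event for its rescaled profile. By \eqref{stat}, $\fh^n[g^{n,k}]\Rightarrow\Psi B^k$ as $n\to\infty$.

The conditioning does not affect the increments outside $[-k,k]$. So $B^k$ and the rescaled profile of $g^{n,k}$ lie below $(A+2)(1+|u|)$, except with probability $Ce^{-k/C}$. By (C1), $\Psi B^k\Rightarrow\Psi\ff$ as $k\to\infty$. Let $k_n\to\infty$ slowly enough, and put $g^n=g^{n,k_n}$. Then $\fh^n[g^n]\Rightarrow\Psi\ff$, and Lemma \ref{lem:loc} applies to $g^n$.

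Run $g^n$ and $h^n$ with the same clocks. For fixed $K$ and $I=[-2Kn,2Kn]$, contraction gives
\[
\sup\big|\fh^n[g^n_I]-\fh^n[h^n_I]\big|\le n^{-1/2}\max_I|g^n-h^n|\to0 .
\]
Since $\fh^n[h^n]\ge\fh^n[h^n_I]$, it follows that $\inf_{\mc K}\fh^n[h^n]$ is bounded below in probability, for each compact $\mc K$. Thus Lemma \ref{lem:loc} applies to $h^n$ as well. Letting $n\to\infty$ and then $K\to\infty$, we find that $\sup_{\mc K}|\fh^n[h^n]-\fh^n[g^n]|\to0$ in probability.
\end{proof}

\subsection{Upper semicontinuous initial profiles}

\begin{proof}[Proof of Theorem \ref{thm:fp}(ii)]
Fix a compact $\mc K\subset(0,\infty)\times\R$. We construct fields $\underline X^n$ and $\overline X^n$, both converging to $\Psi\ff$, such that
\begin{equation}\label{sandwich}
\underline X^n-o(1)\le\fh^n[h^n]\le\overline X^n\quad\text{on $\mc K$, with probability tending to $1$.}
\end{equation}
This suffices. Indeed, the pair is tight, and each of its limit points consists of two ordered fields with the same law, which must be equal. Below we use that a Lipschitz profile can be approximated from below, with uniform error $O(n^{-1/2})$, by a rescaled height function. We call this a discretization.

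\emph{Upper bound.} For $k>A$ put $\overline\ff_k(u)=\sup_v\{\ff(v)-k|u-v|\}$. These functions are Lipschitz, are at most $A(1+|u|)$, and converge to $\ff$ in UC. Let $\overline h^{n,k}$ be the maximum of $h^n$ and a discretization of $\overline\ff_k$ which differs from $h^n$ by even integers. Its rescaled profile converges locally uniformly to $\overline\ff_k$. By part (i) and (C2), we can take $\overline X^n=\fh^n[\overline h^{n,k_n}]$, with $k_n\to\infty$ slowly.

\emph{Lower bound.} Choose points $u_1,u_2,\dots$ such that the points $(u_i,\ff(u_i))$ are dense in the graph of $\ff$ over $\{\ff>-\infty\}$. Fix $k$, and let $\delta$ and $t_n$ be given by Proposition \ref{prop:wedge} for $\epsilon=k^{-2}$. Put $s_n=t_n/(2n^{3/2})\le1/k$. For each $i$ there are sites $z_i^n$ with $z_i^n/(2n)\to u_i$ and $n^{-1/2}h^n(z^n_i)\to\ff(u_i)$. Also $\Phi_{t_n}h^n\ge h^n(z^n_i)+\mc G_{t_n}(z^n_i,\cdot)$. So for large $n$, with probability at least $1-1/k$,
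\[
\fh^n[h^n](s_n,u)\ge\ff(u_i)-2/k\qquad\text{for all $i\le k$ and $|u-u_i|\le\delta/4$.}
\]
Define
\[
\underline\ff_k(u)=(-k)\vee\max_{i\le k}\{\ff(u_i)-2/k-N_k|u-u_i|\},
\]
where $N_k$ is so large that $\underline\ff_k=-k$ at distance more than $\delta/4$ from $\{u_1,\dots,u_k\}$. Then $\underline\ff_k\le A(2+|u|)$ and $\underline\ff_k\to\ff$ in UC. On the event above we have $\underline\ff_k\le\fh^n[h^n](s_n,\cdot)\vee(-k)$.

Let $X^{n,k}$ and $U^{n,k}$ be the fields started at time $s_n$, with the same clocks, from a discretization of $\underline\ff_k$ and from the height function $x\mapsto x\bmod2$. Apply the upper bound of Corollary \ref{cor:var}(a) to the first of these initial data, and the lower bound to the second and to $\Phi_{t_n}h^n$. Since $R=o(\sqrt n)$, with probability at least $1-2/k$ for large $n$,
\[
X^{n,k}\le\fh^n[h^n]\vee(U^{n,k}-k)+o(1)\qquad\text{on }\mc K .
\]
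Let $k=k_n\to\infty$ slowly. By part (i) and (C2), $X^{n,k_n}\Rightarrow\Psi\ff$, and $U^{n,k_n}$ is tight. So with probability tending to $1$, the term $U^{n,k_n}-k_n$ is below $X^{n,k_n}-1$ on $\mc K$ and can be dropped. This proves \eqref{sandwich} with $\underline X^n=X^{n,k_n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dl}]
We use \cite[Theorem 1.1]{DZ}. It states that a random function $\mc M(u,s;v,t)$ of rational arguments, $s<t$, is the restriction of a directed landscape if it has three properties:
\begin{itemize}
\item $\mc M(o;p)+\mc M(p;p')\le\mc M(o;p')$ for space-time points with increasing times;
\item its increments over consecutive time intervals are independent;
\item for each $p$, the function $\mc M(p;\cdot)$ has the law of $\mc L(p;\cdot)$.
\end{itemize}
The first two properties hold for $\mc L^n$, by monotonicity and by independence of the clocks. Theorem \ref{thm:fp}(ii), applied to a wedge, gives tightness and the third property for every limit point.
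\end{proof}

\section{Proof of the comparison principle}\label{sec:comp}

\subsection{Decomposition into layers}
Since $h_0(0)=0$, we may add the point $(t,y)=(0,0)$ to the list and assume that $\sum_j\theta_j=0$. For integers $0\le\xi_j<m\le n$, let $\mc Z^\xi$ be defined like $\mc Z$, with $y_j+\xi_j$ in place of $y_j$. At each time the height is a simple random walk, so for every admissible $q$,
\begin{equation}\label{shift}
|\E^q\mc Z^\xi-\E^q\mc Z|\le C\sqrt{(m-1)/n}.
\end{equation}

Let $0=s_0<\dots<s_K=t_k$ be a partition which contains all the $t_j$, and put $\tau_l=s_{l+1}-s_l$. Consider the process which uses rates $q'$ up to time $s_l$ and rates $q$ afterwards. Telescoping over $l$, and using duality on each interval before $s_l$, we get
\begin{equation}\label{telescope}
\E^q\mc Z^\xi-\E^{q'}\mc Z^\xi=\sum_{l=0}^{K-1}\big\langle\psi^\xi_l,(P^q_{\tau_l}-P^{q'}_{\tau_l})\varphi^\xi_l\big\rangle ,
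\end{equation}
where
\begin{align*}
\varphi^\xi_l(h)&=\E\exp\Big(\frac\ii{\sqrt n}\sum_{j:\,t_j\ge s_{l+1}}\theta_j\,\Phi^q_{t_j-s_{l+1}}h(y_j+\xi_j)\Big),\\
\psi^\xi_l(h)&=\E\exp\Big(\frac\ii{\sqrt n}\sum_{j:\,t_j\le s_l}\theta_j\,\Phi^{q',*}_{s_l-t_j}h(y_j+\xi_j)\Big).
\end{align*}
These functions have modulus at most $1$. They belong to $\mc C_\theta$ and $\mc C_{-\theta}$ for the same imaginary $\theta$.

\subsection{Sparse defects}

\begin{proof}[Proof of Theorem \ref{thm:comp}(ii)]
We may assume that $0<\varepsilon_n\le1$. Take $q'=\bar q$, so that $\sigma_x=c_x\bar\sigma$. Use the partition formed by the $t_j$, and a common shift $\xi_j=\xi$. The dynamics $\bar q$ is translation invariant, so
\[
\|\nabla_xP^{\bar q,*}_s\psi_l^\xi\|=\|\nabla_{x-\xi}P^{\bar q,*}_s\psi_l^0\| .
\]
By \eqref{duhamel}, the Cauchy-Schwarz inequality and \eqref{energy} for $q$, the squared modulus of the $l$-th term of \eqref{telescope} is at most
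\[
\frac18\int_0^{\tau_l}\sum_x\frac{(c_{x+\xi}-1)^2}{c_{x+\xi}}\ \bar\sigma\,\|\nabla_xP^{\bar q,*}_s\psi_l^0\|^2\,ds .
\]
By \eqref{energy} for $\bar q$, the average of this expression over $0\le\xi<m$ is at most $n\varepsilon_n/(4m)$. With \eqref{shift} we obtain
\[
|\E^q\mc Z-\E^{\bar q}\mc Z|\le C\sqrt{n\varepsilon_n/m}+C\sqrt{(m-1)/n}.
\]
Take $m=\lceil n\sqrt{\varepsilon_n}\,\rceil$.
\end{proof}

\subsection{The one-layer estimate}
An \emph{obstacle} is a function $G:\Z\to[-\infty,\infty)$ which is finite exactly on a non-empty subset of $[-n^4,n^4]$. Its set of near-maximizers is
\[
M_w(h,G):=\{z:\ h(z)+G(z)\ge\max(h+G)-w\}.
\]
This set depends only on $\eta$. If $h-h'$ is within $e$ of a constant on $[-n^4,n^4]$, then
\begin{equation}\label{stable}
M_w(h,G)\subset M_{w+2e}(h',G).
\end{equation}

Let $Q^2\le\ell\le n$, and set
\[
H=\sqrt\ell\,\log^4n,\qquad D=\ell\log^3n .
\]
Split the indices $j$ into two non-empty sets $J$ and $J'$. Given obstacles $(G_j)_{j\in J}$ and $(F_j)_{j\in J'}$, define
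\begin{equation}\label{phipsi}
\begin{aligned}
\varphi(h)&=\exp\Big(\frac\ii{\sqrt n}\sum_{j\in J}\theta_j\max(h+G_j)\Big),\\
\psi(h)&=\exp\Big(-\frac\ii{\sqrt n}\sum_{j\in J'}\theta_j\max(-h+F_j)\Big),
\end{aligned}
\end{equation}
and
\[
E_w=\Big\{h:\ \dist\Big(\bigcup_{j\in J}M_w(h,G_j),\ \bigcup_{j\in J'}M_w(-h,F_j)\Big)\le2D\Big\}.
\]

\begin{proposition}[One-layer estimate]\label{prop:layer}
For $\tau\le\ell^{3/2}/4$ and admissible $q$, uniformly in the obstacles,
\[
\big|\langle\psi,(P^q_\tau-P^0_\tau)\varphi\rangle\big|\le C\log n\ \frac{H^2}{n}\ \nu(E_{6H})+\ngl .
\]
\end{proposition}

\begin{proof}
The sequences $\min(\sigma_x,2^p)$, $p=0,1,\dots$, lead from the TASEP to $q$ in at most $C\log n$ steps. It is therefore enough to prove the bound, without the factor $\log n$, for two admissible sequences with $\sigma'_x\le\sigma_x\le2\sigma'_x$. Put $\varphi_s=P^q_s\varphi$ and $\psi_s=P_s^{q',*}\psi$. By \eqref{duhamel}, we must bound
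\begin{equation}\label{target}
\int_0^\tau\sum_x\sqrt{\sigma_x\sigma'_x}\int|\nabla_x\varphi_s|\,|\nabla_x\psi_{\tau-s}|\,d\nu\,ds .
\end{equation}
By \eqref{speed}, the sites $|x|>n^5$ contribute $\ngl$.

\emph{Step 1: restriction to $E_{3H}$.} Fix $s\le\tau$ and $x$, and let $h\sim\nu$. Up to a constant, $h^x$ also has law $\nu$. We apply Proposition \ref{prop:apriori} with $r=\log^3n$ to both functions; here $W=4\sqrt\ell$. W.o.p., for all $|y|\le n^4$,
\begin{equation}\label{good}
|\Phi_sh(y)-h(y)+s/2|\le H,
\end{equation}
and $\Phi_sh^x(y)=\Phi_sh(y)$ whenever $|x-y|>D$. Moreover $|\Phi_sh^x-\Phi_sh|\le2$ everywhere.

By \eqref{stable}, all maximizers of $\Phi_sh+G_j$ and of $\Phi_sh^x+G_j$ then lie in $M_{3H}(h,G_j)$. If $x$ is at distance more than $D$ from all these sets, the two maxima agree for each $j\in J$, and so $\varphi(\Phi_sh^x)=\varphi(\Phi_sh)$. Since $\nabla_x\varphi_s(h)=\E[\varphi(\Phi_sh^x)-\varphi(\Phi_sh)]$, this proves that
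\[
\int|\nabla_x\varphi_s|\,\mathbf 1\Big\{\dist\Big(x,\bigcup_{j\in J}M_{3H}(h,G_j)\Big)>D\Big\}\,d\nu=\ngl .
\]
By the symmetry $h\mapsto-h$, the same holds for $\psi_{\tau-s}$ and the sets $M_{3H}(-h,F_j)$. Outside $E_{3H}$, every $x$ is at distance more than $D$ from one of the two unions. So we may restrict the integral in \eqref{target} to $E_{3H}$, at a cost of $\ngl$.

\emph{Step 2: the energy on $E_{3H}$.} By the Cauchy-Schwarz inequality it remains to show that
\begin{equation}\label{locenergy}
\int_0^\tau\sum_x\sigma_x\int_{E_{3H}}|\nabla_x\varphi_s|^2\,d\nu\,ds\le C\frac{H^2}{n}\nu(E_{6H})+\ngl ,
\end{equation}
together with the same bound for $\psi$ and $\sigma'$. The latter follows by the symmetry $h\mapsto-h$.

Let $\mc Q(\varphi)=\sum_x(q_x+\imax)|\nabla_x\varphi|^2$ be the carr\'e du champ of $L^q$. The flip at $x$ preserves $|\nabla_x\varphi_s|$ and the law of $\eta$, and it exchanges local maxima and minima at $x$. By \eqref{stable} it maps $E_{3H}$ into $E_{4H}$. Since $\sigma_x\le2(1+q_x)$, the left side of \eqref{locenergy} is at most
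\[
4\int_0^\tau\int_{E_{4H}}\mc Q(\varphi_{\tau-s})\,d\nu\,ds=4\,\E^q\int_0^\tau\mathbf 1_{E_{4H}}(h_s)\,\mc Q(\varphi_{\tau-s})(h_s)\,ds ,
\]
where we used stationarity. By \eqref{good} and \eqref{stable}, for each $s$ we have w.o.p.\ $\mathbf 1_{E_{4H}}(h_s)\le\mathbf 1_{E_{6H}}(h_0)$. Also $\mc Q(\varphi_s)\le n^6$ by \eqref{speed}. So we may replace the indicator by $\mathbf 1_{E_{6H}}(h_0)$, at a cost of $\ngl$.

The remaining time integral is the predictable quadratic variation of the martingale $\varphi_{\tau-s}(h_s)$. Its conditional mean given $h_0$ is the conditional variance of $\varphi(h_\tau)$. Hence
\[
\E^q\Big[\mathbf 1_{E_{6H}}(h_0)\int_0^\tau\mc Q(\varphi_{\tau-s})(h_s)\,ds\Big]\le\E^q\Big[\mathbf 1_{E_{6H}}(h_0)\,\big|\varphi(h_\tau)-\varphi(h_0-\tau/2)\big|^2\Big].
\]
By \eqref{good}, w.o.p.\ $|\varphi(h_\tau)-\varphi(h_0-\tau/2)|\le CH/\sqrt n$. This proves \eqref{locenergy}.
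\end{proof}

\subsection{Arbitrary conductances}

\begin{proof}[Proof of Theorem \ref{thm:comp}(i)]
Put $\zeta=Q/\sqrt n$, which is less than $1$ for large $n$. Choose
\[
\ell=n\zeta^{3/5}\ge Q^2,\qquad m=\lceil n\zeta^{1/5}\rceil .
\]
Let the $\xi_j$ be independent and uniform on $\{0,\dots,m-1\}$. Use \eqref{telescope} with $q'\equiv0$ and a partition of mesh at most $\ell^{3/2}/4$. We can take $K\le C(n/\ell)^{3/2}=C\zeta^{-9/10}$.

Fix $l$, and put $J=\{j:t_j\ge s_{l+1}\}$ and $J'=\{j:t_j\le s_l\}$. Using two independent families of clocks, define
\[
G_j(z)=\mc G^q_{t_j-s_{l+1}}(z,y_j+\xi_j)\quad(j\in J),\qquad F_j(z)=\mc G^0_{s_l-t_j}(z,y_j+\xi_j)\quad(j\in J')
\]
for $|z-y_j-\xi_j|\le n^3$, and let these functions be $-\infty$ elsewhere. Let $\varphi$ and $\psi$ be given by \eqref{phipsi}. By Corollary \ref{cor:var}(a), the functions $\varphi_l^\xi$ and $\psi_l^\xi$ are uniformly within $CR/\sqrt n$ of the averages of $\varphi$ and $\psi$ over the clocks. By bilinearity and Proposition \ref{prop:layer}, the $l$-th term of \eqref{telescope}, averaged over $\xi$, has modulus at most
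\[
C\frac R{\sqrt n}+C\log n\ \frac{H^2}n\ \E\,\nu(E_{6H}),
\]
where $\E$ averages over the obstacles.

Let $j\in J$ and $j'\in J'$. The obstacles $G_j$ and $F_{j'}$ are independent. The TASEP is translation invariant, so $F_{j'}$ has the law of $F(\cdot-\xi_{j'})$, for a random obstacle $F$ independent of $\xi_{j'}$. We apply Lemma \ref{lem:overlap} with $w=6H$, conditionally on $G_j$ and $F$, and sum over the pairs $(j,j')$. This gives
\[
\E\,\nu(E_{6H})\le C\,\frac{H^4\log^4n}{Dm}=C\,\frac{\ell\log^{17}n}{m}.
\]
Summing over $l$ and using \eqref{shift}, we obtain
\[
|\E^q\mc Z-\E^0\mc Z|\le C\zeta^{1/10}+C\zeta^{-9/10}\big\{\zeta\log^2n+\zeta^{3/5}\zeta^{2/5}\log^{26}n\big\}\le C\zeta^{1/10}\log^{26}n .\qedhere
\]
\end{proof}

\section{Auxiliary results}\label{sec:aux}

We prove here Lemma \ref{lem:overlap}, used in Section \ref{sec:comp}, and Proposition \ref{prop:wedge}, used in Section \ref{sec:proof}. The first one concerns only the simple random walk, and needs no regularity of the obstacles.

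\subsection{Near-maximizers of a random walk}

\begin{lemma}\label{lem:count}
Let $1\le w\le n$ and $N=\lceil20w\log n\rceil^2$, and let $h\sim\nu$. For every obstacle $G$, the expected number of blocks $B_i=[iN,(i+1)N]$ which meet $M_w(h,G)$ is at most $C$.
\end{lemma}

\begin{proof}
Fix $i$ and put $p=\lceil w\rceil$. W.o.p.\ the numbers of up-steps in $B_{i-1}$ and in $B_{i+1}$ are both within $\sqrt N\log n$ of $N/2$. On this event, turn $p$ uniformly chosen down-steps of $B_{i-1}$ into up-steps, and $p$ uniformly chosen up-steps of $B_{i+1}$ into down-steps. Keep the function fixed to the left of $B_{i-1}$, and call the result $\tilde h$. Then $\tilde h=h+2p$ on $B_i$, and $\tilde h=h$ outside $\tilde B_i=B_{i-1}\cup B_i\cup B_{i+1}$. If $M_w(h,G)$ meets $B_i$, then $\max(\tilde h+G)>\max(h+G)$. So all maximizers of $\tilde h+G$ lie in $\tilde B_i$.

Given the number of up-steps in a block, their positions are uniform, both for $h$ and for $\tilde h$. Comparing binomial coefficients, we see that the law of the increments of $\tilde h$, restricted to the above event, has density with respect to $\nu$ at most
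\[
\Big(\frac{N/2+\sqrt N\log n+p}{N/2-\sqrt N\log n-p}\Big)^{2p}\le C .
\]
Here we used that $\sqrt N\ge10p\log n$. Therefore
\[
\nu\big(M_w(h,G)\cap B_i\ne\emptyset\big)\le C\,\nu\big(\text{the leftmost maximizer of $h+G$ is in }\tilde B_i\big)+\ngl .
\]
Sum over the blocks which meet $[-n^4,n^4]$.
\end{proof}

\begin{lemma}[Peaks and valleys]\label{lem:overlap}
Let $D\ge1$, $\sqrt D\log n\le w\le n/3$ and $m\le n$. Let $G$ and $F^\xi=F(\cdot-\xi)$, $0\le\xi<m$, be obstacles. Then
\[
\sum_{\xi=0}^{m-1}\nu\Big(\dist\big(M_w(h,G),M_w(-h,F^\xi)\big)\le2D\Big)\le C\,\frac{w^4\log^4n}{D}.
\]
\end{lemma}

\begin{proof}
For $x\in\Z$ define
\[
A_x(G)=\Big\{h:\ \max_z\{h(z)-h(x)+G(z)\}\le\max_{|z-x|\le2D}G(z)+2w\Big\}.
\]
This event is empty unless $x$ is within $2D$ of $[-n^4,n^4]$. W.o.p.\ we have $|h(z)-h(x)|\le w$ for all such $x$ and all $|z-x|\le2D$. In that case
\begin{equation}\label{implic}
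\dist(x,M_w(h,G))\le2D\ \Longrightarrow\ h\in A_x(G)\ \Longrightarrow\ \dist(x,M_{3w}(h,G))\le2D .
\end{equation}
The second implication and Lemma \ref{lem:count} give, for every obstacle,
\begin{equation}\label{sumA}
\sum_x\nu(A_x(G))\le C(w^2\log^2n+D)\le Cw^2\log^2n .
\end{equation}

Orient the increments of $h$ away from $x$. They are independent, and each $h(z)-h(x)$ is a non-decreasing function of them. So $\{h\in A_x(G)\}$ is a decreasing event and $\{-h\in A_x(F^\xi)\}$ is an increasing one. By the Harris inequality and the symmetries of $\nu$,
\[
\nu\big(h\in A_x(G),\ -h\in A_x(F^\xi)\big)\le\nu(A_x(G))\,\nu(A_{x-\xi}(F)).
\]
If the two sets of near-maximizers are within $2D$ of each other, then at least $D$ sites $x$ are within $2D$ of both. By the first implication in \eqref{implic}, the sum in the statement is at most
\[
\frac1D\sum_x\nu(A_x(G))\sum_\xi\nu(A_{x-\xi}(F))+\ngl .
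\]
Apply \eqref{sumA} to both sums.
\end{proof}

\subsection{A lower bound for the wedge}
We show that a wedge quickly produces a plateau of macroscopic width. The plateau is built by repeated doubling.

\begin{lemma}[Doubling the plateau]\label{lem:plateau}
Let $\ell\le n$, $8R\le W\le\ell/20$ and $t=\ell^2/(4W)$. If $h\ge0$ on $I=[-\ell,\ell]$, then
\[
\P\big(\Phi_th+t/2\ge-27W\text{ on }[-2\ell,2\ell]\big)\ge1-C\,\frac{Q+\sqrt\ell}{W}-\ngl .
\]
\end{lemma}

\begin{proof}
We may assume that $W\ge\sqrt\ell$. For $|j|\le9$ let $g^j\sim\nu_{b_j}$ be independent, where $b_j=jW/\ell$. Note that $b_jt=j\ell/4$. Put $\phi_j(y)=b_jy+tb_j^2/2$. Outside an event of probability $C(Q+\sqrt\ell)/W$, we have
\begin{align*}
&|\Phi_tg^j+t/2-\phi_j|\le W/32\ \text{ on }[-2\ell,2\ell] &&(|j|\le9),\\
&g^j\le g^{j\pm1}-W/2\ \text{ on }I^\pm,\qquad g^j\le10W\ \text{ on }I &&(|j|\le8).
\end{align*}
The first line follows from Lemma \ref{lem:upper}, stationarity and Doob's inequality. The second follows from Hoeffding's maximal inequality.

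Given $|y|\le2\ell$, choose $|j|\le8$ with $|y+b_jt|\le\ell/8$. Then
\[
\phi_{j\pm1}(y)-\phi_j(y)=\pm\frac W\ell(y+b_jt)+\frac W8\le\frac W4 ,
\]
and hence
\[
\Phi_tg^j_{I^\pm}(y)\le\Phi_tg^{j\pm1}(y)-W/2\le\Phi_tg^j(y)-W/8 .
\]
By Corollary \ref{cor:var}(b), w.o.p.\ for all these $y$ we get $\Phi_tg^j(y)=\Phi_tg^j_I(y)$. This is at most $\Phi_th(y)+10W$, because $g^j_I\le h+10W$. Since $\phi_j(y)\ge-16W$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:wedge}
Let $\gamma<\frac12$ and $\epsilon>0$. There are $\delta\in(0,\epsilon)$ and times $t_n\le\epsilon n^{3/2}$ such that, for all large $n$, all admissible $q$ and all $z$,
\[
\P\big(\mc G_{t_n}(z,y)+t_n/2\ge-\epsilon\sqrt n\ \text{ for all }|y-z|\le\delta n\big)\ge1-\epsilon .
\]
\end{proposition}

\begin{proof}
We may take $z=0$. Let $\ell_0$ be the power of $2$ in $[\delta n,2\delta n)$, and put
\[
\ell_k=2^{-k}\ell_0,\qquad W_k=\delta^{1/4}\sqrt n/k^2 .
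\]
Let $K$ be the largest $k$ with $\ell_k\ge20\delta^{1/4}\sqrt n$. Then $K\le C\log n$, and $8R\le W_k\le\ell_k/20$ for $1\le k\le K$ and large $n$. The initial wedge is at least $-40\delta^{1/4}\sqrt n$ on $[-\ell_K,\ell_K]$.

Using the Markov property, apply Lemma \ref{lem:plateau} with $(\ell_k,W_k)$ for $k=K,K-1,\dots,1$. The total time is
\[
t_n=\sum_{k=1}^K\frac{\ell_k^2}{4W_k}\le C\delta^{7/4}n^{3/2}.
\]
At that time the centered height is at least $-C\delta^{1/4}\sqrt n$ on $[-\ell_0,\ell_0]$, unless one of the steps fails. The probability of a failure is at most
\[
C\sum_{k=1}^K\frac{Q+\sqrt{\ell_k}}{W_k}+\ngl\le C\delta^{1/4}+o(1).
\]
Choose $\delta$ small.
\end{proof}

\end{document}
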